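\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sO}{\mathsf{O}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
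\numberwithin{equation}{section}
\title{Full-dimensional invariant tori of vortex patches\\ for Euler equations in the unit disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the Euler equations in the unit disc have invariant tori of full dimension, made of analytic vortex patches, arbitrarily close to the Rankine vortex of almost every radius. Every Fourier mode of the boundary is excited. The tori are Lagrangian, the motion on them is almost periodic with rationally independent frequencies, and they exist for most sequences of amplitudes in a Hilbert cube. No external parameter is used. The wall enters through a formula which expresses the normal frequencies, at finite amplitude, by the moments of a positive measure. We combine it with a control of the amplitude-frequency map that is uniform in the number of excited modes.
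\end{abstract}
\tableofcontents

\section{Introduction}
An ideal incompressible fluid filling the unit disc $\mathbb D\subset\mathbb C$ is described by its vorticity $\boldsymbol\omega$, which solves
\begin{equation}\label{Euler}
\partial_t\boldsymbol\omega+\nabla^\perp\boldsymbol\Psi\cdot\nabla\boldsymbol\omega=0,\qquad \Delta\boldsymbol\Psi=\boldsymbol\omega,\qquad \boldsymbol\Psi|_{\partial\mathbb D}=0.
\end{equation}
Bounded data generate unique global solutions \cite{Y}. The characteristic function of a domain, called a vortex patch, keeps this form, and a smooth boundary stays smooth \cite{BC,Ch,De}. These results give no bound on the boundary which is uniform in time. The Rankine vortices $b\mathbb D$, $0<b<1$, are stationary. If the boundary of a nearby patch of the same area is written $\sqrt{b^2+2r(t,\vartheta)}\,e^{\ii\vartheta}$, then $r$ solves the quasi-linear equation
\begin{equation}\label{CD}
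\partial_tr+\partial_\vartheta\Big(\boldsymbol\Psi\big(t,\sqrt{b^2+2r}\,e^{\ii\vartheta}\big)\Big)=0.
\end{equation}
This equation is Hamiltonian on the space $L^2_0(\T)$ of real functions with zero mean, for the symplectic form $\mathcal W(f,g)=\int_\T g\,\partial_\vartheta^{-1}f$; see \cite[Sec.~2]{HR}. Its linearization at $r=0$ has the solutions
\begin{equation}\label{linsol}
\sum_{j\geqslant1}r_j\cos\big(\varphi_j+j\vartheta-\Omega_j(b)t\big),\qquad \Omega_j(b)=\tfrac12\big(j-1+b^{2j}\big).
\end{equation}
In general no $r_j$ vanishes, and \eqref{linsol} moves on an infinite-dimensional Lagrangian torus. We ask whether such motions exist for the nonlinear equation.

Solutions with one mode persist as uniformly rotating patches, in the plane \cite{Bu} and in the disc \cite{HHHM}. Hassainia and Roulley \cite{HR} proved that solutions with finitely many modes persist as quasi-periodic patches, for radii in a Cantor set which depends on the amplitudes. Their work is our starting point. It identifies the term $b^{2j}$, created by the wall, as the one which removes the resonances of the planar problem. Quasi-periodic patches are also known near Kirchhoff ellipses \cite{BHM}, near annuli \cite{HHR}, and for other active scalars \cite{HHM,HmR}. In these works the admissible size of the solution depends on the number of modes, so that one cannot let this number tend to infinity. Almost periodic Euler flows of another kind were obtained in \cite{FM} by gluing localized steady flows.

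Let us recall what is known on infinite-dimensional KAM tori for PDE. When the equation contains infinitely many external parameters, such tori were constructed by P\"oschel \cite{Po02} and Bourgain \cite{Bo}, among others; see also \cite{BMP}, and \cite{WY1} for a nonlinearity with a derivative. For a fixed equation the frequencies have to be moved by the amplitudes, as in \cite{KP}. Bernier, Gr\'ebert and Robert \cite{BGR} achieved this for semilinear Schr\"odinger equations on a sparse set of modes. Sparse tori were then found for perturbations of the mKdV and Benjamin--Ono equations \cite{WY2,Hu}. Bernier and Procesi \cite{BP} removed the sparsity for semilinear Schr\"odinger equations, and proposed the Lagrangian property as the geometric meaning of full dimension. We know of no earlier full-dimensional KAM torus for an equation with derivatives in the nonlinearity and no external parameters. The corresponding entry of \cite[Table~1]{WY2} is empty.

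Our main result provides such tori for the Euler equations.

\begin{theo}\label{main}
For almost every $b\in(0,1)$ and for all $S,\varepsilon>0$, there are numbers $\varrho_j>0$ and a compact set $\cC\subset\prod_{j\geqslant1}(0,\varrho_j]$, of measure at least $1-\varepsilon$ for the product of the normalized Lebesgue measures, with the following property. To each $\xi\in\cC$ correspond real numbers $c,\mu_1,\mu_2,\ldots$ and a function $\mathbf r:\T^{\mathbb N^*}\times\T\to\R$ such that:
\begin{enumerate}[label=(\roman*)]
\item \textnormal{(Invariant torus)} The functions $\mathbf r(\varphi,\cdot)$ have zero mean, and are holomorphic and bounded by $\varepsilon$ for $|{\rm Im}\,\vartheta|<S$. The map $\varphi\mapsto\mathbf r(\varphi,\cdot)$ is a homeomorphism onto its image. With $\omega_j=\mu_j-jc$, the function $\mathbf r(\varphi+\omega t,\vartheta)$ solves \eqref{CD} for all $t\in\R$ and all $\varphi$.
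\item \textnormal{(Frequencies)} The numbers $\omega_j$, $j\geqslant1$, are rationally independent. They are close to $-\Omega_j(b)$, in the sense that $|c-\frac12|\leqslant\varepsilon$ and $|\mu_j-\frac12(1-b^{2j})|\leqslant\varepsilon b^{3j/2}$.
\item \textnormal{(Amplitudes)} The particles of the boundary, labelled by $\theta\in\T$, follow the paths
$$t\mapsto b\,e^{\ii(\theta+ct)}\sum_l z_l\exp\Big(\ii\sum_jl_j(\varphi_j+j\theta+\mu_jt)\Big),\qquad z_{-\ee_j}=\frac{\sqrt{\xi_j}}{j}\quad\text{for all }j\geqslant1.$$
The sum runs over the finitely supported integer sequences and converges absolutely, and $(\ee_j)$ is the canonical basis.
\item \textnormal{(Full dimension)} For every $\varphi$, the tangent vectors $\partial_{\varphi_j}\mathbf r(\varphi,\cdot)$, once normalized, form a Riesz basis of a Lagrangian subspace of $(L^2_0(\T),\mathcal W)$, that is, of a subspace equal to its $\mathcal W$-orthogonal.
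\item \textnormal{(Linear stability)} Along these motions, every solution of the linearization of \eqref{CD} satisfies $\|\rho(t)\|_{H^k}\leqslant C_k(1+|t|)\|\rho(0)\|_{H^k}$ for all $k\geqslant0$ and $t\in\R$.
\end{enumerate}
\end{theo}

By (i) and (ii), each of these solutions is almost periodic and dense in its torus. By (iv), no normal direction is left. The theorem has the following limits. As in \cite{BGR,BP}, the $\varrho_j$ decrease very fast, and we give no rate. The measure is taken on the amplitudes, and we do not claim that typical initial patches are almost periodic. Finally, the proof uses the wall and does not apply to the whole plane.

We now describe the proof. Following P\"oschel \cite{Po02}, see also \cite{BB,BGR,BP}, we excite the modes one after the other, each with an amplitude much smaller than the previous ones. For a sparse torus the next mode can be taken very large. Here it has to be $n+1$, and we must understand its resonances on an $n$-dimensional torus whose size is not small in terms of $n$. The problem is also nearly resonant. In the frame of the particles the frequencies are $\frac12(1-b^{2j})$, so that the high modes are exponentially close to the planar resonance responsible for filamentation \cite{Dr,CDG}. Three facts allow us to proceed.

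First, we work with the particle paths. The contour dynamics is then an ordinary differential equation in a Banach space, as is classical \cite[Ch.~8]{MB}. The normal part of its linearization is a Hilbert transform plus an operator with analytic kernel, and there is no transport term to straighten.

Second, to each torus we attach the infinite twist matrix $M=(\partial\mu_p/\partial\xi_j)_{p,j\geqslant1}$, which includes the modes that are not yet excited. We compute it at the equilibrium. On an exponentially weighted space it equals $-\frac14{\rm Id}$ plus a compact operator, and it is invertible for all but countably many $b$ (Proposition~\ref{twist0}). It changes arbitrarily little in operator norm when a mode is excited (Proposition~\ref{cont}). Hence its finite sections of large order remain uniformly invertible throughout the construction.

Third, some divisors, such as $\mu_{n+1}-\mu_p$, involve only modes which are not yet excited, and the twist gives no information on them. They are exponentially small, and we cannot treat them as perturbations of their values at the equilibrium. We prove instead that
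$$\tfrac12-\mu_p=\tfrac12\langle X^p\rangle+O(b^{3p})$$
for a positive function $X$ close to $b^2$ (Proposition~\ref{moment}). This function locates the points where the complexified boundary of the patch meets the wall. Its positivity excludes cancellations for all large $p$ at once.

The Newton scheme of Section~\ref{secKAM} is proved in full. It uses classical devices: reversibility \cite{Mo}, travelling waves \cite{BFM}, and complex neighborhoods of the parameter sets \cite{Po01}. The radial transversality argument of Section~\ref{secmes} goes back to Eliasson \cite{El}.

\paragraph{Notations.}
\begin{enumerate}[label=\textbullet]
\item We set $x=b^2$, $\sigma=\frac34\log\frac1b$ and $w=e^{\ii\theta}$. For complex numbers, $[f,g]={\rm Im}(\bar fg)$.
\item Integrals on $\T$ are normalized, and $\langle\cdot\rangle$ is the mean over all the angles.
\item For a finitely supported integer sequence $l$, we write $|l|=\sum j|l_j|$ and $\bj\cdot l=\sum jl_j$.
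\item We set $\ee_{-j}=-\ee_j$, $\ee_0=0$ and $\chi_p=e^{\ii(\ee_p\cdot\varphi+p\theta)}$.
\item Frequency sequences are odd: $\mu_{-p}=-\mu_p$. We set $\mathbb I_n=\{0\}\cup\{p\in\Z:|p|>n\}$, and $\mu_\bp=\mu_{p_1}+\mu_{p_2}+\mu_{p_3}$ for $\bp\in\mathbb I_n^3$.
\end{enumerate}

\section{Lagrangian reformulation}
\subsection{Equation for the boundary particles}
Write the patch as $bD_t$. Then $D_t$ is carried by the velocity $\ii\nabla\psi$, where
$$\psi(z)=\frac1{2\pi}\int_{D_t}G(z,\zeta)\,dA(\zeta),\qquad G(z,\zeta)=\log|z-\zeta|-\log|1-xz\bar\zeta|.$$
Let $z(\theta)$ be a positively oriented parametrization of $\partial D_t$, and let a prime denote evaluation at $\theta'$. By Stokes' formula, the velocity at $z(\theta)$ is
\begin{equation}\label{U}
U(z)=-\int_\T\log|z-z'|\,z_\theta'\,d\theta'+\frac x2\int_\T\frac{|z'|^2z'_\theta}{1-x\bar zz'}\,d\theta'.
\end{equation}
A solution of $\partial_tz=U(z)$ made of smooth Jordan curves in $\{|z|<1/b\}$ therefore gives a patch solution of \eqref{Euler}, together with the paths of its boundary particles. The map $U$ commutes with rotations and with changes of the parameter $\theta$.

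We look for solutions $e^{\ii ct}z(\varphi+\nu t,\theta)$, with $\varphi\in\T^n$, $\nu\in\R^n$ and
\begin{equation}\label{ansatz}
z(\varphi,\theta)=e^{\ii\theta}\sum_{l\in\Z^n}z_l\,e^{\ii l\cdot(\varphi+\bj\theta)},\qquad z_l\in\R.
\end{equation}
Given amplitudes $a=(a_1,\ldots,a_n)$, the equations to solve are
\begin{equation}\label{E}
E:=\nu\cdot\partial_\varphi z+\ii cz-U(z)=0,\qquad E_\ell:=\ell(z)-(1,a)=0,
\end{equation}
where $\ell=(\ell_0,\ldots,\ell_n)$, $\ell_0(z)=\langle[z,z_\theta]\rangle$ and $\ell_j(z)=z_{-\ee_j}$. The condition on $\ell_0$ says that the mean area is $\pi$. We always write $\xi_j=j^2a_j^2$. From \eqref{ansatz},
\begin{equation}\label{ztheta}
z_\theta=\bj\cdot\partial_\varphi z+\ii z.
\end{equation}
Hence the curve at time $t$ is the image of $z(\varphi+\omega t,\cdot)$, with $\omega=\nu-c\bj$.

\subsection{Symmetries}
A function $\sum f_{l,p}e^{\ii(l\cdot\varphi+p\theta)}$ has \emph{charge} $k$ if $f_{l,p}=0$ unless $p=\bj\cdot l+k$. It is \emph{even} if its coefficients are real and \emph{odd} if they are imaginary. A \emph{vector} is a function of charge $1$, and a \emph{scalar} is a real function of charge $0$. Thus $z$ is an even vector, while $z_\theta$, $\partial_{\varphi_j}z$, $U(z)$ and $E$ are odd vectors. The bracket of two vectors is a scalar. It is odd if they have the same parity, and even if they have opposite parities.

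An operator is a family $R(\varphi)$ acting in $\theta$ by $Rw^q=\sum_lR_{pq}(l)e^{\ii l\cdot\varphi}w^p$, where $p=q+\bj\cdot l$. It is \emph{real} if it preserves real functions, \emph{reversible} if its entries are imaginary, and \emph{reversibility preserving} if they are real. For complex values of the parameters we use the complexifications of these real vector spaces. Real analytic maps and identities extend to them.

\section{Linearization and equilibrium frequencies}
\subsection{Triangular form of the linearized operator}
Let $L=\nu\cdot\partial_\varphi+\ii c-dU(z)$ and $\bn=-\ii z_\theta/|z_\theta|^2$. Since $[\bn,z_\theta]=1$, every vector can be written $f=[f,z_\theta]\bn+[\bn,f]z_\theta$. Define
$$\cL=\nu\cdot\partial_\varphi+\partial_\theta\mathbf G,\qquad \mathbf G\rho=\int_\T G(z,z')\rho'\,d\theta'.$$
The operator $\mathbf G$ is symmetric, and $\partial_\theta\mathbf G$ is real and reversible.

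\begin{lem}\label{tri}
For every scalar $u$ and every vector $\hat z$,
$$L(uz_\theta)=(\nu\cdot\partial_\varphi u)z_\theta+uE_\theta,\qquad [L\hat z,z_\theta]=\cL[\hat z,z_\theta]-[\hat z,E_\theta].$$
\end{lem}
\begin{proof}
Invariance under changes of parameter gives $dU(uz_\theta)=uU_\theta$, and the first identity follows. Next, $[z_\theta,U]=\partial_\theta(\psi(z))$. Put $\rho=[\hat z,z_\theta]$. In the direction $\hat z$ the domain gains the area $\rho\,d\theta$, so the variation of $\psi(z(\theta))$ is $\mathbf G\rho+[\hat z,U]$. Differentiating the previous relation, we get
$$[z_\theta,dU\hat z]=\partial_\theta\mathbf G\rho+[\hat z,U_\theta].$$
It remains to add the identity $[(\nu\cdot\partial_\varphi+\ii c)\hat z,z_\theta]=\nu\cdot\partial_\varphi\rho-[\hat z,(\nu\cdot\partial_\varphi+\ii c)z_\theta]$.
\end{proof}

\subsection{Non-resonance at the equilibrium}
The Rankine vortex is $z=w$, $c=\frac12$. Expanding the logarithms gives $\partial_\theta\mathbf G=-\ii\diag(\mu^0_p)$, where, for $p,q\geqslant1$,
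\begin{equation}\label{mu0}
\mu_p^0=\tfrac12(1-x^p),\qquad \mu^0_p+\mu^0_q-\mu^0_{p+q}=\tfrac12(1-x^p)(1-x^q).
\end{equation}

\begin{defin}
A sequence $\mu$ satisfies ${\rm D}_n(\gamma,\tau)$ if, with $\nu=(\mu_1,\ldots,\mu_n)$,
\begin{equation}\label{Dn}
|\nu\cdot l+\mu_\bp|\geqslant\gamma|l|^{-\tau}\qquad\text{for all }l\in\Z^n\setminus\{0\},\ \bp\in\mathbb I_n^3.
\end{equation}
It satisfies ${\rm D}_n$ if this holds for some $\gamma,\tau>0$.
\end{defin}

\begin{remark}\label{count}
Suppose that $\mu_p\to\frac12$ exponentially fast, uniformly on a set of parameters. For $0<\delta<\frac12$, each function $\mu_\bp$ is then within $\delta$ of one among $O(|\log\delta|^3)$ of them. Thus a bound $|\{|\nu\cdot l+\mu_\bp|\leqslant\delta\}|\leqslant C_1\delta^\kappa$, valid for all $\bp$ and $\delta$, gives the bound $CC_1\delta^{\kappa/2}$ for the union of these sets over $\bp$.
\end{remark}

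\begin{lem}\label{dioph0}
For almost every $b$, the sequence $\mu^0$ satisfies ${\rm D}_n$ for all $n$.
\end{lem}
\begin{proof}
Fix $n$ and a compact interval $I\subset(0,1)$. The function $f=2(\nu\cdot l+\mu^0_\bp)/|l|$ is a polynomial in $x$, bounded by $8$ on the unit disc, and its coefficient of degree $j\in\{1,\ldots,n\}$ is $-l_j/|l|$. These polynomials form a normal family whose closure does not contain $0$. By compactness there are $q_0\geqslant1$ and $c_0>0$ such that all of them satisfy $\max_{q\leqslant q_0}|f^{(q)}|\geqslant c_0$ on $I$. R\"ussmann's lemma \cite[Thm.~17.1]{Ru} then gives $|\{x\in I:|f|\leqslant\delta\}|\leqslant C\delta^{1/q_0}$, where $C$ depends only on $I$, $q_0$, $c_0$ and a bound for $\|f\|_{C^{q_0+1}(I)}$. By Remark~\ref{count}, \eqref{Dn} fails on a subset of $I$ of measure at most $C\sum_l(\gamma|l|^{-\tau})^{1/(2q_0)}$. Take $\tau>2q_0n$ and let $\gamma\to0$.
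\end{proof}

\section{Functions, operators and normal forms}
\subsection{Function spaces}
For a \emph{width} $s>0$, functions and operators are measured by
$$\|f\|_s=\sum_{l,p}(1+|p|)e^{s|l|+\sigma|p|}|f_{l,p}|,\qquad \|R\|_s=\sum_le^{s|l|}\sup_{p,q}e^{\sigma(|p|+|q|)}|R_{pq}(l)|.$$
Both are algebra norms, and they do not change when an idle angle is added. On scalars and vectors, the maps $\partial_{\varphi_j}$, $\partial_\theta$ and $(R,f)\mapsto Rf$ are bounded from width $s$ to width $s-\delta$, with norm $O(1/\delta)$.

\begin{lem}\label{analytic}
There are $\varepsilon_0,C>0$, depending only on $b$, such that the maps
$$z\mapsto U(z),\qquad z\mapsto R(z):=\partial_\theta\mathbf G+\tfrac\ii2\diag(\sgn p)$$
are holomorphic and bounded by $C$, for the norms $\|\cdot\|_s$, on the complex ball $\|z-w\|_s<2\varepsilon_0$. This remains true if $\sigma$ is replaced by $0$ in both norms, and if one component $l_j$ is omitted from the weight $e^{s|l|}$.
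\end{lem}
\begin{proof}
Write $z=w+\sum f_{l,k}e^{\ii l\cdot\varphi}w^k$. Then
\begin{equation}\label{Q}
\frac{z-z'}{w-w'}=1+\sum f_{l,k}e^{\ii l\cdot\varphi}Q_k,\qquad Q_k=\frac{w^k-w'^k}{w-w'}.
\end{equation}
Up to a sign, $Q_k$ is a sum of $|k|$ distinct monomials $w^pw'^{-q}$ with $|p|+|q|\leqslant|k|+1$. By Young's inequality, the coefficients of $Q_{k_1}\cdots Q_{k_d}$ are bounded by $\prod|k_i|/\max|k_i|$. They vanish unless $|p|+|q|\leqslant\sum(|k_i|+1)\leqslant2d\max|k_i|$. The coefficients of the $\theta$-derivative of this product are thus bounded by $2d\prod|k_i|$. Expand the logarithm of \eqref{Q} in a power series. This logarithm and its $\theta$-derivative are then kernels of operators of norm at most $2\sum_{d\geqslant1}(e^\sigma\|z-w\|_s)^d$. The same holds for their conjugates. The kernel $\log|w-w'|$ contributes $-\frac\ii2\diag(\sgn p)$ to $\partial_\theta\mathbf G$. This settles the part of $R$ coming from $\log|z-z'|$. Applying these operators to $z_\theta$, we also bound the first integral in \eqref{U} and its $\theta$-derivative.

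For the wall, use the Wiener algebra in $(\varphi,\theta,\theta')$ with weight $e^{s|l|+\sigma(|p|+|q|)}$, whose norm dominates the operator norm. There $xz\bar z'$ has norm at most $x(e^\sigma+C\varepsilon_0)^2$. This is less than $1$ for small $\varepsilon_0$, because $xe^{2\sigma}=b^{1/2}$. The remaining terms and their $\theta$-derivatives are therefore convergent power series. We have only used that the weight in $l$ is submultiplicative, and $\sigma$ may be replaced by $0$ throughout.
\end{proof}

\subsection{Normal forms}\label{secNF}
A \emph{normal form of level $n$} is an operator
$$\cN=\cD+B,\qquad \cD=\nu\cdot\partial_\varphi-\ii\diag(\mu_p),\qquad\nu=(\mu_1,\ldots,\mu_n),$$
where $B$ is real and reversible, and its only entries are $B_{pq}(\ee_p-\ee_q)$ with $|p|,|q|\leqslant n$.

Set $(\tilde\ee_p,\tilde p)=(\ee_p,0)$ if $|p|\leqslant n$, and $(\tilde\ee_p,\tilde p)=(0,p)$ otherwise. The \emph{reduced index} of a coefficient $f_{l,p}$ is $\hat l=l-\tilde\ee_p$. That of an entry $R_{pq}(l)$ is $\hat l=l-\tilde\ee_p+\tilde\ee_q$. The operators $\cD$ and $\ad\cD:R\mapsto\cD R-R\cD$ multiply these coefficients respectively by
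$$\ii(\nu\cdot\hat l-\mu_{\tilde p})\qquad\text{and}\qquad\ii(\nu\cdot\hat l-\mu_{\tilde p}+\mu_{\tilde q}).$$
Multiplication by $B$ changes none of $\hat l,\tilde p,\tilde q$. In particular $B$ commutes with $\cD$.

For a scalar we have $\bj\cdot\hat l=\tilde p$. So the terms with $\hat l=0$ form the space $V$ of scalars spanned by $\chi_p$, $|p|\leqslant n$. Let $\Pi$ be the projection on $V$. The even and odd parts $V_+$ and $V_-$ have dimensions $n+1$ and $n$, and $B$ maps $V_\pm$ into $V_\mp$. The restriction of $B$ to $V$ determines $B$.

For an operator we have $\bj\cdot\hat l=\tilde p-\tilde q$. So the part $\lfloor R\rfloor$ of $R$ with $\hat l=0$ consists of a block of the same type as $B$ and of the entries $R_{pp}(0)$, $|p|>n$.

We define
\begin{equation}\label{inverses}
\cN^{-1}=\cD^{-1}-B\cD^{-2},\qquad(\ad\cN)^{-1}=\sum_{k=0}^2(-\ad B)^k(\ad\cD)^{-k-1}
\end{equation}
on the terms with $\hat l\neq0$, and as zero on the others. Likewise $(\nu\cdot\partial_\varphi)^{-1}$ is zero on constants. Under ${\rm D}_n$ these operators are bounded, with an arbitrarily small loss of width. On the terms with $\hat l\ne0$, the operators \eqref{inverses} are inverses up to errors containing the factor $B^2$.

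\section{Reducible tori and their twist matrix}
\subsection{Inversion of the linearized problem}
By \emph{data of level $n$} we mean amplitudes $a$ together with $\cT=(z,c,\mu,B,\Phi)$. Here $(\mu,B)$ defines a normal form $\cN$ of level $n$, and $\Phi$ is real and reversibility preserving. The errors of the data are $E$, $E_\ell$ and the operator
$$F=\Phi^{-1}\cL\Phi-\cN.$$
The Rankine vortex gives the data $\cT_0=(w,\frac12,\mu^0,0,{\rm Id})$ of level $0$, without error. We set
$${\rm d}_s(\cT,\tilde\cT)=\|z-\tilde z\|_s+|c-\tilde c|+\sup_{p\geqslant1}e^{2\sigma p}|\mu_p-\tilde\mu_p|+\|B-\tilde B\|_s+\|\Phi-\tilde\Phi\|_s.$$
All data below satisfy ${\rm d}_s(\cT,\cT_0)<\varepsilon_0$. After reducing $\varepsilon_0$, the objects $\Phi^{-1}$ and $\bn$ are well defined and, by \eqref{mu0},
\begin{equation}\label{3wave}
\mu_p\geqslant\tfrac14(1-x),\qquad\mu_p+\mu_q-\mu_{p+q}\geqslant\tfrac14(1-x)^2\qquad(p,q\geqslant1).
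\end{equation}
Put
$$y_j=a_j^{-1}\partial_{\varphi_j}z,\qquad\rho_j=[y_j,z_\theta].$$
For families depending on $a$, these are extended to $a_j=0$ by continuity. Since $Ly_j=a_j^{-1}\partial_{\varphi_j}E$, Lemma~\ref{tri} gives
\begin{equation}\label{nil}
\cL\rho_j=[a_j^{-1}\partial_{\varphi_j}E,z_\theta]+[y_j,E_\theta],\qquad B\Pi\Phi^{-1}\rho_j=\Pi\big(\Phi^{-1}\cL\rho_j-F\Phi^{-1}\rho_j\big).
\end{equation}

Given an odd vector $g$ and $\kappa\in\R^{n+1}$, we look for an even vector $\hat z$ and numbers $\beta_j,\hat c$ such that
\begin{equation}\label{lin}
L\hat z+\sum_{j=1}^n\beta_jy_j+\hat cz_\theta=g,\qquad d\ell(z)\hat z=\kappa.
\end{equation}
By \eqref{ztheta}, the left side of the first equation is the differential of $E$ in the direction $(\hat z,\hat\nu,\hat c)$, where
\begin{equation}\label{nuhat}
\hat\nu_j=\beta_j/a_j+j\hat c.
\end{equation}
Assume that the map $\cA_1:\R^n\to V_-$, $\beta\mapsto\sum\beta_j\Pi\Phi^{-1}\rho_j$, is invertible. For $v_0\in V_+$, define successively
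\begin{equation}\label{solve}
\begin{gathered}
\beta=\cA_1^{-1}\big(\Pi\Phi^{-1}[g,z_\theta]-Bv_0\big),\qquad\tilde g=g-\sum\beta_jy_j,\qquad v=v_0+\cN^{-1}\Phi^{-1}[\tilde g,z_\theta],\\
f=[\bn,\tilde g-L((\Phi v)\bn)],\qquad\hat c=\langle f\rangle,\qquad u=(\nu\cdot\partial_\varphi)^{-1}f,\qquad\hat z=(\Phi v)\bn+uz_\theta.
\end{gathered}
\end{equation}
Let $\cA_2:V_+\to\R^{n+1}$ be the map $v_0\mapsto d\ell(z)\hat z$ obtained for $g=0$. If it is invertible, exactly one $v_0$ gives $d\ell(z)\hat z=\kappa$, and we always make this choice. By Lemma~\ref{tri}, the residual $\mathcal R$ in the first equation of \eqref{lin} has the components
\begin{equation}\label{resid}
\begin{aligned}
{}[\mathcal R,z_\theta]&=\Phi\big(Fv+(\cN\cN^{-1}+\Pi-{\rm Id})\Phi^{-1}[\tilde g,z_\theta]\big)-[\hat z,E_\theta],\\
[\bn,\mathcal R]&=\nu\cdot\partial_\varphi u+\langle f\rangle-f+u[\bn,E_\theta].
\end{aligned}
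\end{equation}
These identities remain valid when the inverses in \eqref{solve} are truncated.

\begin{defin}
A \emph{regular $n$-torus} consists of data of level $n$ such that all $a_j>0$, the errors $E,E_\ell,F$ vanish, $\mu$ satisfies ${\rm D}_n$, and $\cA_1,\cA_2$ are invertible.
\end{defin}

For a regular torus, \eqref{nil} shows that $B=0$ on $V_-$, so $B^2=0$. By \eqref{resid}, the formulas \eqref{solve} then solve \eqref{lin} exactly. The solution is unique: by Lemma~\ref{tri}, any solution satisfies \eqref{solve} with $v_0=\Pi\Phi^{-1}[\hat z,z_\theta]$. Note that $\cT_0$ is a regular $0$-torus, with $\cA_2=2$.

\subsection{The twist matrix}\label{secM}
Let $\cT$ be a regular $n$-torus. For all $p,j\geqslant1$ we define a number $M_{pj}$, the rate of change of $\mu_p$ with $\xi_j$, by means of a deformation $z(t)$.

\smallskip\noindent$\blacktriangleright$ \emph{Case $j\leqslant n$.} Solve \eqref{lin}--\eqref{nuhat} with $g=0$ and $\kappa=(0,\ee_j/(2j^2a_j))$, and call the solution $(z_1,\dot\nu,\dot c)$. The deformation is $(z+tz_1,\nu+t\dot\nu,c+t\dot c)$.

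\smallskip\noindent$\blacktriangleright$ \emph{Case $j>n$.} Add an angle $\varphi_j$ with frequency $\mu_j$. The \emph{harmonic} $k$ of a function is its part proportional to $e^{\ii k\varphi_j}$. On scalars of harmonic $k=\pm1,\pm2$, the divisors of $\nu\cdot\partial_\varphi$ and of $\cD$ become
$$\nu\cdot l+k\mu_j\qquad\text{and}\qquad\nu\cdot\hat l+k\mu_j-\mu_{\tilde q},\quad\tilde q=kj+\bj\cdot\hat l.$$
By \eqref{Dn} and \eqref{3wave} they have lower bounds independent of $j$, with one exception: $\cD\chi_{\pm j}=0$. Hence there is a unique even vector $\zeta_j$, of harmonics $\pm1$, such that
$$L\zeta_j=0,\qquad[\zeta_j,z_\theta]=\Phi\cos(\varphi_j+j\theta).$$
It is given by the second line of \eqref{solve} with $v=\cos(\varphi_j+j\theta)$ and $\tilde g=0$. Set $\lambda_j=\ell_j(\zeta_j)$, assume that $\lambda_j\neq0$, and let $z_1=\zeta_j/(j\lambda_j)$.

The formulas \eqref{solve} also give the unique solution of \eqref{lin} among functions of harmonics $0,\pm2$. Let $(z_2,\dot\nu,\dot c)$ be the solution of \eqref{lin}--\eqref{nuhat} for
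$$g=\tfrac12d^2U(z_1,z_1),\qquad\kappa=(-\ell_0(z_1),0).$$
The deformation is $(z+tz_1+t^2z_2,\nu+t^2\dot\nu,c+t^2\dot c)$. It solves \eqref{E} up to $O(t^3)$, with $\xi_j=t^2$. If the frequency of $\varphi_j$ is changed to $\mu_j+t^2M_{jj}$, the coefficient of $t^3$ in $E$ is
\begin{equation}\label{g3}
g_3=(\dot\nu\cdot\partial_\varphi+M_{jj}\partial_{\varphi_j}+\ii\dot c)z_1-d^2U(z_1,z_2)-\tfrac16d^3U(z_1,z_1,z_1).
\end{equation}
We define $M_{jj}$ by requiring that the coefficient of $\chi_j$ in $\Phi^{-1}[g_3,z_\theta]$ vanish. In that coefficient $M_{jj}$ appears with the factor $\ii/(2j\lambda_j)$. By Lemma~\ref{tri}, this condition is necessary for $g_3$ to lie in the range of $L$.

\smallskip\noindent$\blacktriangleright$ \emph{The other entries.} In both cases set $M_{pj}=\dot\nu_p$ for $p\leqslant n$. Along the deformation, expand $\Phi^{-1}\cL(t)\Phi=\cN+tW_1+t^2W_2+\cdots$. For $p>n$ and $p\neq j$, set
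\begin{equation}\label{Mpj}
M_{pj}=\begin{cases}\ii\big\langle w^{-p}W_1w^p\big\rangle&\text{if }j\leqslant n,\\[1mm]
\ii\big\langle w^{-p}\big(W_2-W_1(\cN+\ii\mu_p)^{-1}W_1\big)w^p\big\rangle&\text{if }j>n.\end{cases}
\end{equation}
The inverse is defined as in \eqref{inverses}, and acts on functions of charge $p$ and harmonics $\pm1$. Its divisors are $\nu\cdot\hat l\pm\mu_j+\mu_p-\mu_{\tilde q}$, with $\tilde q=p\pm j+\bj\cdot\hat l$. They are controlled by \eqref{Dn} if $\hat l\ne0$ and by \eqref{3wave} if $\hat l=0$, so no term is excluded.

\begin{remark}\label{floquet}
Let $k=1$ if $j\leqslant n$, and $k=2$ if $j>n$. Let $f(t)$ be smooth in $t$ and of charge $p$, with $f(0)$ a nonzero multiple of $\Phi w^p$. If $(\cL(t)+\ii\mu_p+\ii t^k\mathsf m)f(t)=O(t^{k+1})$, then $\mathsf m=M_{pj}$. Indeed, apply $\Phi^{-1}$ and take the coefficient of $t^kw^p$. For $k=2$, only the harmonics $\pm1$ of $\partial_tf(0)$ contribute, and the equation at order $t$ determines them.
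\end{remark}

Fix a rational number $\eta\in(0,\sigma]$. Matrices act on sequences with the norm $\sup_je^{\eta j}|v_j|$, and their operator norm is
$$\|M\|=\sup_p\sum_je^{\eta(p-j)}|M_{pj}|.$$
Let $P_n$ be the projection on the first $n$ coordinates, and let $M_{(n)}=(M_{pj})_{p,j\leqslant n}$.

\subsection{Twist at the equilibrium}
\begin{prop}\label{twist0}
At $\cT_0$, all $\lambda_j$ are equal to $1$. The twist matrix is $M^0=-\frac14{\rm Id}+\mathcal K$, where $\mathcal K$ is bounded and $\|({\rm Id}-P_n)\mathcal K\|\to0$. It is invertible for all $b$ outside a countable set.
\end{prop}
\begin{proof}
\textbf{Step 1: the deformation.} Let $\alpha=t/j$. We claim that
\begin{equation}\label{Vstate}
z(t)=w\Big(1+\alpha\chi_{-j}+\alpha^2\big(\tfrac{j-1}2+A\chi_{-j}^2\big)\Big),\qquad A=-\frac{jx^{2j}}{(1-x^j)^2}.
\end{equation}
For small $\alpha$, the Cauchy--Pompeiu formula gives the convergent expansion
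$$\overline{U(z)}=-\frac\ii2\bar z+\frac\ii2\sum_{k\geqslant1}\big(\mathfrak m_{-k}-x^k\overline{\mathfrak m_k}\big)z^{k-1},\qquad\mathfrak m_k=\frac1{2\pi\ii}\oint\bar\zeta\zeta^kd\zeta.$$
Up to $O(\alpha^3)$, the only moments of \eqref{Vstate} which contribute are
$$\mathfrak m_{-j}=\overline{\mathfrak m_j}=\alpha e^{\ii\varphi_j},\qquad\mathfrak m_{-2j}=\alpha^2Ae^{2\ii\varphi_j},\qquad\overline{\mathfrak m_{2j}}=\alpha^2(A+j)e^{2\ii\varphi_j}.$$
Thus $E=O(\alpha^3)$ when $c=\frac12-(j-1)\mu_j^0\alpha^2$ and $4\mu_j^0A=A-x^{2j}(A+j)$. The latter holds for our $A$. Moreover $\ell_0(z)=1+O(\alpha^4)$ and $[w\chi_{-j},w_\theta]=\cos(\varphi_j+j\theta)$. By uniqueness, the claim holds and $\lambda_j=1$.

\textbf{Step 2: the entries.} At $\varphi_j=0$, write $G(z,z')=\sum G_{pq}w^pw'^{-q}$. By \eqref{Q},
$$G(z,z')=\log|w-w'|+\log\big|1+\alpha Q_{1-j}+\alpha^2\big(\tfrac{j-1}2+AQ_{1-2j}\big)\big|+{\rm Re}\sum_{k\geqslant1}\frac{x^k}kz^k\bar z'^k,$$
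where $Q_{1-j}=-\sum_{k=1}^{j-1}w^{-k}w'^{k-j}$. Hence $G_{pq}=G_{qp}$ and, for $p\geqslant1$ and up to $O(\alpha^3)$,
$$G_{p,p+j}=\tfrac\alpha2x^{p+j},\quad G_{p,p-j}=\tfrac\alpha2\Gamma_{pj},\quad G_{pp}=-\tfrac{\mu_p^0}p+\tfrac{\alpha^2}2\Theta_{pj},\quad G_{j,-j}=\alpha^2\big(x^j-\tfrac12\big)\big(A+\tfrac{j-1}2\big),$$
with
$$\Gamma_{pj}=x^p+(x^{j-p}-1)\mathbf 1_{p<j},\qquad\Theta_{pj}=(j-1)x^p+(p+j)x^{p+j}+(j-p)x^{j-p}\mathbf 1_{p<j}.$$
For $p\neq j$, formula \eqref{Mpj} reads
$$j^2M^0_{pj}=-\frac p2\Theta_{pj}+\sum_\pm\frac{p(p\pm j)(G_{p,p\pm j}/\alpha)^2}{\mu_p^0\pm\mu^0_j-\mu^0_{p\pm j}}.$$
In view of \eqref{mu0}, this is
\begin{equation}\label{offdiag}
j^2M^0_{pj}=-\frac p2\Theta_{pj}+\frac{p(p+j)x^{2p+2j}}{2(1-x^p)(1-x^j)}-\frac{p\,|j-p|\,\Gamma_{pj}^2}{2(1-x^{\min(p,j)})(1-x^{|j-p|})}.
\end{equation}
For the diagonal, consider the odd scalar $f=[\partial_{\varphi_j}z,z_\theta]=\sum f_k\chi_j^k$. It has $f_0=0$ and $f_1=-f_{-1}=\frac{\ii\alpha}2+O(\alpha^3)$. By Lemma~\ref{tri} and the definition of $M_{jj}$, we have $\cL f=O(\alpha^3)$, and the coefficient of $\chi_j$ in $\cL f$ is $O(\alpha^4)$. The coefficients of $\chi_j^2$ and $\chi_j$ give
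\begin{gather*}
(2\mu^0_j-\mu^0_{2j})f_2+2jG_{2j,j}f_1=O(\alpha^3),\\
\big(\alpha^2j^2M^0_{jj}+\tfrac j2\alpha^2\Theta_{jj}-jG_{j,-j}\big)f_1+jG_{j,2j}f_2=O(\alpha^4).
\end{gather*}
Eliminating $f_2$, we find
\begin{equation}\label{diagM}
M^0_{jj}=-\frac{j-1}{4j}-\frac{x^{2j}(1-2x^j)}{2(1-x^j)^2}.
\end{equation}

\textbf{Step 3: invertibility.} Keep $\eta$ fixed and let $x$ be complex, with $|x|\leqslant x_1<e^{-\eta}$. By \eqref{offdiag},
$$|M^0_{pj}|\leqslant Cp^2x_1^p\quad(j<p),\qquad|M^0_{pj}|\leqslant C\Big(x_1^p+\frac{j-p}p\Big)\quad(j>p).$$
Together with \eqref{diagM}, this shows that the weighted sum of the row $p$ of $\mathcal K$ is $O(1/p)$.

In the first column, $M^0_{11}=-\frac12x^2+O(x^3)$ and $M^0_{p1}=O(p^2|x|^{p+1})$ for $p\geqslant2$. Divide this column by $x^2$. We get a holomorphic family on $\{|x|<e^{-\eta}\}$ of the form $-\frac14{\rm Id}$ plus compact. At $x=0$ it is upper triangular, with diagonal entries $-\frac12$ and $-\frac{j-1}{4j}$, $j\geqslant2$. A vector in its kernel vanishes for large indices by the bound on the rows, and then vanishes by back substitution. The analytic Fredholm theorem \cite[Ch.~VII, Thm.~1.9]{Ka} says that such a family, if injective at one point, is invertible outside a discrete set. Since $b^2<e^{-\eta}$ and $\eta$ is rational, only countably many $b$ are excluded.
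\end{proof}

\subsection{Boundary effect on the normal frequencies}
\begin{prop}\label{moment}
There are $\varepsilon_1,C>0$, depending only on $b$, with the following property. Let $\cT$ be a regular $n$-torus with ${\rm d}_s(\cT,\cT_0)\leqslant\varepsilon\leqslant\varepsilon_1$ for some $s\geqslant2\log\frac1b$. Then there is a real function $X$ on $\T^{n+1}$ such that $|X-x|\leqslant C\varepsilon$ and
$$\big|\tfrac12-\mu_p-\tfrac12\langle X^p\rangle\big|\leqslant Cb^{3p}\qquad\text{for all }p>n.$$
\end{prop}
\begin{proof}
Write $\Phi={\rm Id}+\Psi$. The entry $(p,p)$ at $l=0$ of the identity $\cL\Phi=\Phi\cN$ is
$$\ii\big(\tfrac12-\mu_p\big)\big(1+\Psi_{pp}(0)\big)=R_{pp}(0)+(R\Psi)_{pp}(0).$$
Both $\frac12-\mu_p$ and $\Psi_{pp}(0)$ are $O(e^{-2\sigma p})$. In the sum $\sum_lR_{pq}(-l)\Psi_{qp}(l)$ we have $|q|\geqslant p-|l|$. As $s\geqslant\sigma$, this sum is $O(e^{-4\sigma p})$. Since $e^{-4\sigma}=b^3$, we obtain
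$$\tfrac12-\mu_p=-\ii R_{pp}(0)+O(b^{3p}).$$

Let $H(\varphi,\theta,t)$ be the kernel $G(z,z')-\log|w-w'|$ evaluated at the points $\theta+\frac t2$ and $\theta-\frac t2$. It has period $4\pi$ in $t$. An integration by parts gives
$$R_{pp}(0)=\Big\langle\frac1{4\pi}\int_0^{4\pi}\partial_tH\,e^{-\ii pt}dt\Big\rangle.$$
Extend $z$ and $\bar z$ holomorphically to $|{\rm Im}\,\theta|<2\log\frac1b$. There the quotient \eqref{Q} and its conjugate are $1+O(\varepsilon)$. The wall contributes $-\frac12\log P(t)-\frac12\log P(-t)$ to $H$, where
$$P(t)=1-x\,z(\theta+\tfrac t2)\,\bar z(\theta-\tfrac t2)=1-xe^{\ii t}(1+O(\varepsilon)).$$
In the strip $-3\log\frac1b\leqslant{\rm Im}\,t\leqslant0$, the function $\partial_tH+\frac12\partial_tP/P$ is therefore holomorphic and bounded. On the edges of this strip $|P|$ is bounded below. By Rouch\'e's theorem, $P$ has two zeros in it modulo $4\pi$, counted with multiplicity.

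For real $h$, the number $P(-\ii h)=1-x|z(\theta-\frac{\ii h}2)|^2$ is real. So it vanishes at some real $h=h(\varphi,\theta)=2\log\frac1b+O(\varepsilon)$. The two zeros are then $-\ii h(\varphi,\theta)$ and $2\pi-\ii h(\varphi,\theta+\pi)$. Move the contour to the lower edge, where $|e^{-\ii pt}|=b^{3p}$. The residue theorem gives
$$R_{pp}(0)=\tfrac\ii2\langle e^{-ph}\rangle+O(b^{3p}).$$
We take $X=e^{-h}$.
\end{proof}

\subsection{Admissible tori}
From now on $b$ is transcendental, satisfies the conclusion of Lemma~\ref{dioph0}, and is such that $M^0$ is invertible. Almost every $b$ has these properties.

\begin{defin}\label{adm}
Given $\varepsilon>0$, a regular $n$-torus is \emph{admissible} at the width $s\geqslant2\log\frac1b$ if
$${\rm d}_s(\cT,\cT_0)<\varepsilon,\qquad\sup_{j>n}|\lambda_j-1|<\varepsilon,\qquad\|M-M^0\|<\varepsilon,$$
and if for each $j\leqslant n$ there is $\lambda_j'\in[\frac12,2]$ such that
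\begin{equation}\label{tangent}
\|\lambda_j'\rho_j+\sin(\varphi_j+j\theta)\|_{L^\infty}<\varepsilon e^{-\sigma j}.
\end{equation}
\end{defin}

The point of the next lemma is that its thresholds do not depend on the dimension.

\begin{lem}\label{unif}
If $N$ is large enough and $\varepsilon$ is small enough, in terms of $b$ only, the following holds for all $m\geqslant N$.
\begin{enumerate}[label=(\roman*)]
\item If $\|M-M^0\|<\varepsilon$, then $M_{(m)}$ is invertible. For $p>m$, the row $(M_{pj})_{j\leqslant m}M_{(m)}^{-1}$ has $\ell^1$ norm at most $\frac1{100}$. The last component of $M_{(m)}^{-1}\bj$ is not zero.
\item For every admissible $m$-torus,
$$\inf\big\{|k\mu_{m+1}+\mu_\bp|:\ 1\leqslant|k|\leqslant3,\ \bp\in\mathbb I_{m+1}^3\big\}>0.$$
\end{enumerate}
\end{lem}
\begin{proof}
\textbf{(i)} Let $C_*=2\|(M^0)^{-1}\|$ and $\delta=\varepsilon+\|({\rm Id}-P_{N-1})\mathcal K\|$. We may assume that $C_*\delta\leqslant\frac1{100}$. The matrix $P_mM-\frac14({\rm Id}-P_m)$ is within $\delta$ of $M^0$. It is block triangular, with first block $M_{(m)}$. Hence $\|M_{(m)}^{-1}\|\leqslant C_*$. For $p\geqslant N$, the row $p$ of $M+\frac14{\rm Id}$ has weighted sum at most $\delta$, which gives the second claim. Finally, $v=M_{(m)}^{-1}\bj$ has norm at most $C_*me^{\eta m}$. The last row of the system gives $|m+\frac14v_m|\leqslant C_*\delta m$, so $v_m\ne0$.

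\textbf{(ii)} If $k+\sum\sgn p_i\neq0$, the modulus is at least $\frac14$ for large $N$. Otherwise Proposition~\ref{moment} gives
$$k\mu_{m+1}+\mu_\bp=-\tfrac12\big\langle X^{m+1}\mathsf P(X)\big\rangle+O(b^{3m}),\qquad\mathsf P(X)=k+\sum_{p_i\neq0}\sgn(p_i)X^{|p_i|-m-1}.$$
The numbers $\mathsf P(x)$ belong to the compact set of all sums $k+t_1+t_2+t_3$ with $1\leqslant|k|\leqslant3$ and $t_i\in\{0,\pm x,\pm x^2,\ldots\}$. This set does not contain $0$, because $x$ is transcendental. The polynomials $\mathsf P$ are uniformly Lipschitz near $x$. For small $\varepsilon$, each function $\mathsf P(X)$ thus has a constant sign and a modulus at least $c_0(b)>0$. Also $X\geqslant b^{5/2}$. So the first term has modulus at least $\frac12c_0b^{5(m+1)/2}$, and it dominates the error for large $N$.
\end{proof}

\section{Newton iteration and excitation of new modes}\label{secKAM}
In this section $\cT^*$ is a regular $n$-torus of width $s^*$, with $\inf_{j>n}|\lambda_j|>0$. Its frequencies satisfy ${\rm D}_m(\gamma,\tau)$ for some $m>n$. The indices $n<j\leqslant m$ are called \emph{new}. We regard $\cT^*$ as data of level $m$, whose amplitudes $a^*\in\R^m$ have vanishing new components. Constants may depend on $\cT^*$, $m$, $\gamma$, $\tau$ and on the widths. All our families have the following symmetry.
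\begin{enumerate}[label=(P)]
\item For each new $j$, changing the sign of $a_j$ amounts to translating $\varphi_j$ by $\pi$, and the family does not depend on $\varphi_j$ when $a_j=0$.
\end{enumerate}
In particular $c$ and $\mu$ are even in the new amplitudes.

\subsection{Construction of the family}
\begin{prop}\label{KAM}
For $0<s<s^*$ there are a cube $\mathcal Q$ centered at $a^*$ and a $C^\infty$ family $(\cT(a))_{a\in\mathcal Q}$ of data of level $m$ and width $s$, satisfying \textnormal{(P)}, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\cT(a^*)=\cT^*$, and $\partial_{a_j}z(a^*)=\zeta_j/\lambda_j$ for new $j$. The maps $\cA_1,\cA_2$ of level $m$ are invertible at $a^*$.
\item The errors $E,E_\ell,F$ vanish to infinite order at every point of
$$\cG=\{a\in\mathcal Q:\mu(a)\text{ satisfies }{\rm D}_m(\gamma,\tau)\}.$$
\item For $a\in\cG_+=\cG\cap(0,\infty)^m$, $\cT(a)$ is a regular $m$-torus.
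\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: first approximation.} Let $\cT^{(0)}(a)$ be the affine family equal to $\cT^*$ at $a^*$, with the following derivatives. For $j\leqslant n$, the derivative of $(z,\nu_1,\ldots,\nu_n,c)$ in $a_j$ is the solution of \eqref{lin}--\eqref{nuhat} at level $n$ with $g=0$ and $\kappa=(0,\ee_j)$. For new $j$, $\partial_{a_j}z=\zeta_j/\lambda_j$. All other derivatives are zero. Then (P) holds, and
\begin{equation}\label{orders}
E,E_\ell=O(|a-a^*|^2),\qquad F=O(|a-a^*|).
\end{equation}
At $a^*$ and for new $j$, we have
\begin{equation}\label{newrho}
\lambda_j\rho_j=-\Phi\sin(\varphi_j+j\theta).
\end{equation}
Moreover, \eqref{solve} with $g=0$ and $v_0=\cos(\varphi_j+j\theta)$ gives $\hat z=\zeta_j$. So the maps $\cA_1,\cA_2$ of level $m$ are those of level $n$, completed by the diagonal entries $-1/\lambda_j$ and $\lambda_j$. They are invertible.

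\textbf{Step 2: one iteration.} Let $\mathcal O$ be the complex $h$-neighborhood, for the maximum norm, of a real set which is symmetric in the new amplitudes. Let $K$ be large. Consider holomorphic data on $\mathcal O$, real for real $a$ and satisfying (P). Assume that they are close to their values at $a^*$, as are the $y_j$, and that on $\mathcal O$
\begin{equation}\label{hyp}
|\nu\cdot l+\mu_\bp|\geqslant\tfrac\gamma4|l|^{-\tau}\quad(0<|l|\leqslant K,\ \bp\in\mathbb I_m^3),\qquad\|E\|+|E_\ell|\leqslant h\epsilon,\qquad\|F\|\leqslant\epsilon.
\end{equation}
All inverses are now restricted to the indices $0<|\hat l|\leqslant K$, or $0<|l|\leqslant K$ for $(\nu\cdot\partial_\varphi)^{-1}$. The maps $\cA_1,\cA_2$ are close to those of Step~1, hence uniformly invertible. Indeed, by \eqref{hyp} and analyticity the large indices $l$ give a uniformly small contribution to $\cA_2$, and the other divisors depend continuously on $\mu\in\ell^\infty$.

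Let $\delta\geqslant1/K$. We write $\sO(\epsilon)$ for a quantity bounded by $K^C\epsilon$ on the $h/2$-neighborhood, after a loss of width at most $\delta$. Here $C$ is independent of $K,h,\delta,\epsilon$, and $K^C\epsilon$ is assumed small. Put $\epsilon'=\epsilon(\epsilon+e^{-\delta K/C})$.

Suppose that $f$ is holomorphic on $\mathcal O$ and vanishes for $a_j=0$. The maximum principle on $|a_j|\leqslant h/4$ bounds $f/a_j$ by $4h^{-1}\sup\|f\|$ on the $h/2$-neighborhood. This applies to $\partial_{\varphi_j}E$. Hence \eqref{nil} gives $B|_{V_-}=\sO(\epsilon)$, and so $B^2=\sO(\epsilon)$.

Apply \eqref{solve} with $g=-E$ and $\kappa=-E_\ell$. The resulting $\hat z,\beta,\hat c$ are bounded by $K^Ch\epsilon$ on $\mathcal O$. By (P), for new $j$, the number $\beta_j$ and the component of $v_0$ on $\cos(\varphi_j+j\theta)$ are odd in $a_j$. At $a_j=0$ they vanish, and then \eqref{solve} shows that $\hat z$ does not depend on $\varphi_j$. Consequently the vector $\hat\nu$ of \eqref{nuhat} and the functions $a_j^{-1}\partial_{\varphi_j}\hat z$ are holomorphic and $\sO(\epsilon)$.

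Add $(\hat z,\hat\nu,\hat c)$ to $(z,\nu,c)$. The new error is
$$E^+=\mathcal R+(\hat\nu\cdot\partial_\varphi+\ii\hat c)\hat z-\big(U(z+\hat z)-U(z)-dU(z)\hat z\big),$$
and $E_\ell^+=(\ell_0(\hat z),0)$. By \eqref{resid}, the bound on $B^2$ and Lemma~\ref{analytic}, both are $\sO(h\epsilon')$.

Let $\cN'$ be $\cN$ with $(\mu_1,\ldots,\mu_m)$ replaced by $\nu+\hat\nu$. It satisfies the first bound of \eqref{hyp} with $\gamma/8$. By Lemma~\ref{analytic}, $F'=\Phi^{-1}\cL^+\Phi-\cN'$ is $\sO(\epsilon)$. Set
$$Y=-(\ad\cN')^{-1}F',\qquad\Phi^+=\Phi({\rm Id}+Y),\qquad\cN^+=\cN'+\lfloor F'\rfloor.$$
Since $F'$ is real and reversible, $\cN^+$ is a normal form, and $Y=\sO(\epsilon)$ is real and reversibility preserving. Finally,
$$({\rm Id}+Y)F^+=\big((\ad\cN')Y+F'-\lfloor F'\rfloor\big)+F'Y-Y\lfloor F'\rfloor=\sO(\epsilon').$$
The new data satisfy (P). The data and the $y_j$ have changed by $\sO(\epsilon)$. If \eqref{orders} holds, then $\hat z,\beta,\hat c=O(|a-a^*|^2)$ and $\hat\nu,F',Y=O(|a-a^*|)$. So \eqref{orders} is preserved, and so are the values stated in (i).

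\textbf{Step 3: convergence.} Take $K_k=4^kK_0$, $h_k=K_k^{-\Lambda}$ and $\delta_k=2^{-k-3}(s^*-s)$. Let $\cG_0=\mathcal Q$ be the cube of radius $h_0$. Let $\cT^{(k+1)}$ be given by Step~2 on the $h_k$-neighborhood of $\cG_k$. Let $\cG_{k+1}$ be the set of $a\in\cG_k$ where $\mu^{(k+1)}$ satisfies \eqref{Dn} at level $m$, with constant $\gamma/2$, for $|l|\leqslant K_{k+1}$. By \eqref{orders} and Step~2 we can take
$$\epsilon_0=C_0h_0,\qquad\epsilon_{k+1}=4^\Lambda K_k^C\epsilon_k\big(\epsilon_k+e^{-\delta_kK_k/C}\big).$$
Fix $\Lambda\geqslant2C+\tau+4$, and then take $K_0$ large. By induction, $\epsilon_k\leqslant C_0h_k$ and $\epsilon_{k+1}\leqslant\epsilon_k/K_k$. Thus $\epsilon_k$ decays faster than any power of $K_k$, and the total change $\sum K_k^C\epsilon_k$ is small. By Cauchy's estimates, the derivatives of $\mu^{(k)}$ are bounded by $K_k^{C+1}$ on the $h_k$-neighborhood of $\cG_k$. So the first condition of \eqref{hyp} holds there, and the induction continues.

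\textbf{Step 4: extension.} Choose cutoffs $\phi_k$, even in the new amplitudes, equal to $1$ near $\cG_k$ and supported in its real $h_k/4$-neighborhood, with derivatives of order $d$ bounded by $C_dh_k^{-d}$. The series
$$\cT=\cT^{(0)}+\sum_{k\geqslant0}\phi_k\,\big(\cT^{(k+1)}-\cT^{(k)}\big)$$
converges in $C^\infty$. Near a point of $\bigcap\cG_k$, its partial sums are the $\cT^{(k)}$. At this point the derivatives of order $d$ of their errors are $O(\epsilon_kh_k^{-d})$, and tend to $0$. If $a\in\cG\cap\cG_k$, then $|\mu(a)-\mu^{(k+1)}(a)|_{\ell^\infty}\leqslant2C_0K_{k+1}^{C-\Lambda}$, which gives $a\in\cG_{k+1}$. Hence $\cG\subset\bigcap\cG_k$, and (ii) follows. The argument of Step~2 for the invertibility of $\cA_1,\cA_2$ applies on $\cG$ with $K=\infty$, and gives (iii).
\end{proof}

\subsection{Continuity of the twist matrix}
\begin{prop}\label{cont}
Let $M^*$ be the twist matrix of $\cT^*$. For $a\in\cG_+$ near $a^*$, the twist matrix $M(a)$ of $\cT(a)$ is well defined, and:
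\begin{enumerate}[label=(\roman*)]
\item for $j\leqslant m$ and all $p\geqslant1$, $\partial_{\xi_j}\mu_p(a)=M_{pj}(a)$ and $\partial_{\xi_j}\mu_p(a^*)=M^*_{pj}$;
\item $\|M(a)-M^*\|+\sup_{j>m}|\lambda_j(a)-\lambda_j(a^*)|\leqslant C|a-a^*|$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{(i)} By (P), the function $\partial_{\xi_j}\mu=\partial_{a_j}\mu/(2j^2a_j)$ is smooth on $\mathcal Q$ for the norm $\sup_pe^{2\sigma p}|\cdot|$. By Proposition~\ref{KAM}-(ii), we may differentiate the equations at the points of $\cG$. At $a\in\cG_+$, the case $p\leqslant m$ follows from uniqueness in \eqref{lin}. The case $p>m$ follows from Remark~\ref{floquet} with $f=\Phi w^p$.

At $a^*$, restrict the family to the line parallel to $\ee_j$. If $j\leqslant n$, it is tangent to the deformation of Section~\ref{secM}, again by uniqueness. If $j$ is new, put $a_j=t/j$. The first Taylor coefficient of $z$ is $z_1$ by Proposition~\ref{KAM}-(i). The second one is $z_2$, with the same $\dot\nu_1,\ldots,\dot\nu_n,\dot c$, by uniqueness in \eqref{lin} at level $m$. The equation at order $t^3$ then gives $\partial_{\xi_j}\mu_j=M^*_{jj}$. In both cases the rows $p\leqslant n$ are identified, and so are the rows $p>m$, by Remark~\ref{floquet}.

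There remain the new rows $p\neq j$. On our line $a_p=0$, and the frequencies are even in $a_p$. Differentiating $E$ in $a_p$ and using Lemma~\ref{tri}, we see that $\cL[\partial_{a_p}z,z_\theta]$ vanishes to infinite order at $a^*$. Let $f$ be the coefficient of $e^{\ii\varphi_p}$ in $[\partial_{a_p}z,z_\theta]$. It has charge $p$, it equals $\Phi w^p/(2\lambda_p)$ at $a^*$, and $(\cL+\ii\mu_p)f$ vanishes to infinite order. Remark~\ref{floquet} applies.

\textbf{(ii)} The columns $j\leqslant m$ are covered by (i). Let $j>m$. We extend the formulas of Section~\ref{secM}, at level $m$, to all $a$ near $a^*$. To do so, whenever a divisor $d=\nu\cdot l+\mu_\bp$ has $l\neq0$, we replace $1/d$ by $\phi(d|l|^\tau/\gamma)/d$. Here $\phi$ is smooth and even, vanishes near $0$, and equals $1$ outside $[-\frac12,\frac12]$. Each derivative in $a$ of these multipliers is bounded by a power of $|l|$, uniformly in $\bp$. The formulas are unchanged on $\cG$. As in Step~2 above, they respect (P).

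We use the norms of Lemma~\ref{analytic} with no weight on $l_j$, and with $\sigma$ replaced by $\sigma'\in\{0,\sigma\}$. Every linear operation in \eqref{solve} is then bounded uniformly in $j$, with a small loss of width. The bounds below are uniform in $j$ and $p$, and they also hold for each derivative in $a$.

The norm of $\cos(\varphi_j+j\theta)$ is $(1+j)e^{\sigma'j}$, so $\|\zeta_j\|\leqslant Cje^{\sigma'j}$. The coefficient $\lambda_j$ has weight $j$ when $\sigma'=0$. Hence $\lambda_j$ is bounded with its derivatives. This proves the claim on $\lambda_j$, and shows that $\lambda_j$ stays away from $0$. By Lemma~\ref{analytic},
$$\|z_1\|\leqslant Ce^{\sigma'j},\qquad\|z_2\|\leqslant Ce^{2\sigma'j},\qquad|\beta|+|\dot c|\leqslant C.$$
For new $p$, the function $\beta_p$ is odd in $a_p$. So $\beta_p/a_p$ is bounded with its derivatives, and the same is true of $M_{pj}=\dot\nu_p$ for all $p\leqslant m$.

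For $\sigma'=0$, the terms of \eqref{g3} which do not contain $M_{jj}$ have bounded norm. Their contribution to the coefficient of $\chi_j$ is therefore $O(1/j)$, and $|M_{jj}|\leqslant C$.

Next, $W_1=\Phi^{-1}dR(z_1)\Phi$. Up to derivatives in the angles, which annihilate $w^p$,
$$W_2=\Phi^{-1}\big(\dot\nu\cdot\partial_\varphi\Phi+dR(z_2)\Phi+\tfrac12d^2R(z_1,z_1)\Phi\big).$$
So $\|W_k\|\leqslant Ce^{k\sigma'j}$ for $k=1,2$. In \eqref{Mpj}, each of the two outer indices $p$ provides a factor $e^{-\sigma'p}$. Using both values of $\sigma'$, we conclude that
\begin{equation}\label{decay}
|M_{pj}|+|\nabla_aM_{pj}|\leqslant C\min\big(1,e^{-2\sigma(p-j)}\big)\qquad(p\geqslant1,\ j>m).
\end{equation}
The matrix on the right has finite norm, since $0<\eta\leqslant\sigma$.

It remains to check that the extended entries are equal to $M^*_{pj}$ at $a^*$. By uniqueness in \eqref{lin} at level $m$, the functions $z_1,z_2$ and the numbers $\dot\nu_1,\ldots,\dot\nu_n,\dot c$ are there those of $\cT^*$. This settles all the rows which are not new. Let $p$ be new, and let $Z(a,t)=z+tz_1+t^2z_2$ be the extended deformation. The errors $E$ and $F$ vanish to infinite order at $a^*$. So do $B^2$, by \eqref{nil}, and the factors $1-\phi$. By \eqref{resid}, the error of $Z$ in the first equation of \eqref{E} is $O(t^3)$ plus a function which is flat at $a^*$. Differentiate in $a_p$ at $a^*$, as in (i). The coefficient $f$ of $e^{\ii\varphi_p}$ in $[\partial_{a_p}Z,Z_\theta]$ satisfies
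$$\big(\cL(t)+\ii\mu_p+\ii t^2\dot\nu_p(a^*)\big)f=O(t^3).$$
Remark~\ref{floquet} gives $\dot\nu_p(a^*)=M^*_{pj}$. Now (ii) follows from \eqref{decay}.
\end{proof}

\section{Measure estimates and passage to the limit}\label{secmes}
We fix $N$ large and $\varepsilon$ small, in terms of $b$, so that Lemma~\ref{unif} holds. It suffices to prove Theorem~\ref{main} for such $\varepsilon$.

\subsection{Measure of the set of good amplitudes}
We now use the coordinates $\xi$. Let $\mathcal Q_\varrho(\xi^*)=\{\xi\in[0,\infty)^m:|\xi-\xi^*|_\infty\leqslant\varrho\}$.

\begin{prop}\label{step}
Let $\cT^*$ be an admissible $n$-torus of width $s^*$ which satisfies ${\rm D}_m$, where $m=\max(N,n+1)$. Let $2\log\frac1b\leqslant s<s^*$. There are a family as in Proposition~\ref{KAM} and a measurable set $\mathcal E\subset\cG_+$ such that $|\mathcal Q_\varrho(\xi^*)\setminus\mathcal E|=o(\varrho^m)$ as $\varrho\to0$, and such that for $\xi\in\mathcal E$:
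\begin{enumerate}[label=(\roman*)]
\item $\cT(\xi)$ is an admissible $m$-torus of width $s$, and it satisfies ${\rm D}_{m+1}$;
\item if $m=n+1$, the numbers $\omega_j=\mu_j-jc$, $j\leqslant n$, are rationally independent.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that ${\rm D}_m(2\gamma,\tau_0)$ holds, and apply Proposition~\ref{KAM} with $\gamma$ and $\tau=2(\tau_0+m+2)$. For $\xi\in\cG_+$ near $\xi^*$, the torus $\cT(\xi)$ is admissible. Indeed, the inequalities of Definition~\ref{adm} are strict, Proposition~\ref{cont}-(ii) applies, and \eqref{newrho} gives \eqref{tangent} for the new indices.

\textbf{Step 1: density of $\cG_+$.} On $\mathcal Q_\varrho(\xi^*)$ we have $|\mu-\mu^*|_{\ell^\infty}\leqslant C\varrho$. So \eqref{Dn} holds there for $|l|\leqslant L_\varrho=c_1\varrho^{-1/(\tau_0+1)}$. By Proposition~\ref{cont}-(i) and Lemma~\ref{unif}-(i), $\partial_\xi\nu(\xi^*)$ is invertible. For small $\varrho$ and $|l|>L_\varrho$, one partial derivative of $\nu\cdot l+\mu_\bp$ therefore has modulus at least $1$ on the whole cube. By Remark~\ref{count},
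$$|\mathcal Q_\varrho(\xi^*)\setminus\cG_+|\leqslant C\varrho^{m-1}\sum_{|l|>L_\varrho}|l|^{-\tau/2}\leqslant C\varrho^{m-1}L_\varrho^{-\tau_0-2}=o(\varrho^m).$$
It now suffices to prove ${\rm D}_{m+1}$ and (ii) at almost every point of $\cG_+$ near $\xi^*$.

\textbf{Step 2: the next mode.} In the interior of a small cube, $\xi\mapsto\nu$ is a local diffeomorphism. We may thus work on a ball in the variable $\nu$, where $|\nu|_\infty\leqslant1$. By Lemma~\ref{unif}-(i), continuity and the choice of $N$,
$$|\nabla_\nu\mu_p|_{\ell^1}\leqslant\tfrac1{50},\qquad|\mu_p-\tfrac12|\leqslant\tfrac1{50}\qquad(p>m).$$
The divisors in ${\rm D}_{m+1}$ are $f=\nu\cdot l+k\mu_{m+1}+\mu_\bp$, with $(l,k)\neq0$ and $\bp\in\mathbb I_{m+1}^3$. There are three cases.
\begin{enumerate}[label=\textbullet]
\item If $|k|\leqslant3$ and $l=0$, Lemma~\ref{unif}-(ii) bounds $|f|$ from below at each admissible torus.
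\item If $|k|\leqslant3$ and some $l_i\neq0$, then $|\partial_{\nu_i}f|\geqslant1-\frac6{50}$.
\item If $|k|\geqslant4$, then $|f-\nu\cdot\nabla_\nu f|\geqslant4(\frac12-\frac2{50})-3(\frac12+\frac2{50})>\frac15$. So $t\mapsto f(t\nu)/t$ is monotone along each ray, with a derivative bounded away from $0$.
\end{enumerate}
In the last two cases $|\{|f|\leqslant\delta\}|\leqslant C\delta$. By Remark~\ref{count}, the set where one of these divisors is smaller than $\gamma'|(l,k)|^{-2m-4}$ has measure $O(\sqrt{\gamma'})$. Letting $\gamma'\to0$, we obtain ${\rm D}_{m+1}$ almost everywhere on $\cG_+$ near $\xi^*$.

\textbf{Step 3: the frequencies $\omega$.} Let $m=n+1$ and $\xi\in\cG_+$. Put
$$T=\partial_\xi\omega=M_{(m)}-\bj\otimes\nabla_\xi c,\qquad\dot\rho_i=[\partial_{\xi_i}z,z_\theta].$$
Differentiating \eqref{E} and using \eqref{ztheta} and Lemma~\ref{tri}, we get
$$\cL\rho_p=0,\qquad\cL\dot\rho_i=-\sum_pT_{pi}a_p\rho_p.$$
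The first identity shows that the $\theta$-mean of $\rho_p$ is constant, hence zero by parity. The second shows that the $\theta$-mean of $\dot\rho_i$ is constant, hence equal to $\frac12\partial_{\xi_i}\ell_0(z)=0$. On such functions $\partial_\theta^{-1}\cL$ is symmetric. Therefore
$$J^\top T=T^\top J,\qquad\text{where }J_{pi}=a_p\big\langle\dot\rho_i\,\partial_\theta^{-1}\rho_p\big\rangle.$$
As $\xi\to\xi^*$, we have $J_{mi}\to0$ for $i<m$. By \eqref{newrho} and Proposition~\ref{KAM}-(i),
$$J_{mm}\to\frac1{2m^2\lambda_m^2}\Big(\frac1{2m}+O(e^{-\sigma m})\Big),$$
which is not zero for large $N$.

Suppose that $T$ is singular. Its kernel is then spanned by $v=M_{(m)}^{-1}\bj$, and $T^\top Jv=J^\top Tv=0$. By Lemma~\ref{unif}-(i), $(Jv)_m\neq0$ near $\xi^*$. So the kernel of $T^\top$ is spanned by $Jv$, and it contains no nonzero vector with vanishing last component. The same is trivially true if $T$ is invertible. Thus for $k\in\Z^n\setminus\{0\}$, the gradient of $k\cdot\omega$ does not vanish on $\cG_+$ near $\xi^*$. The zeros of $k\cdot\omega$ in this set form a null set, which proves (ii).
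\end{proof}

\subsection{Proof of Theorem \ref{main}}
\textbf{Step 1: induction on the dimension.} Let $s_\infty=\max(S+1,2\log\frac1b)$ and $s_n=s_\infty+2^{-n}$. For $n\geqslant N$, we construct compact sets $\cC_n\subset\prod_{j\leqslant n}(0,\varrho_j]$ of normalized measure greater than $1-\varepsilon$. On $\cC_n$ we construct admissible $n$-tori $\cT_n(\xi)$ of width $s_n$, with amplitudes $\xi$, satisfying ${\rm D}_{n+1}$, and continuous in $\xi$ for ${\rm d}_{s_n}$. We require that
\begin{equation}\label{cauchy}
\cC_{n+1}\subset\cC_n\times(0,\varrho_{n+1}],\qquad{\rm d}_{s_{n+1}}\big(\cT_{n+1}(\xi,\xi_{n+1}),\cT_n(\xi)\big)\leqslant\epsilon_n,
\end{equation}
where $\epsilon_n\in(0,2^{-n}]$ may be chosen freely once $\cT_n$ is known.

For $n=N$, apply Proposition~\ref{step} to $\cT_0$, which satisfies ${\rm D}_N$ by Lemma~\ref{dioph0}. Take $\varrho_1=\cdots=\varrho_N$ small, and let $\cC_N$ be a large compact subset of $\mathcal E\cap(0,\varrho_1]^N$.

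Suppose that $\cC_n$ is constructed. Proposition~\ref{step} gives a family and a set $\mathcal E_\xi$ for each $\xi\in\cC_n$. Fix $\delta>0$. Let $\Xi_k$ be the set of $\xi\in\cC_n$ such that, for all $\varrho\leqslant1/k$, this family stays within $\epsilon_n/2$ of $\cT_n(\xi)$ on $\mathcal Q_\varrho(\xi,0)$, and $|\mathcal Q_\varrho(\xi,0)\setminus\mathcal E_\xi|\leqslant\delta\varrho^{n+1}$. These sets increase to $\cC_n$. So one of them has outer measure at least $|\cC_n|-\delta$.

For this $k$, choose $\varrho_{n+1}\leqslant\min(1/k,\varrho_n)$ so small that $\cT_n$ varies by at most $\epsilon_n/2$ at this scale. Divide $\R^n$ into cubes of side $\varrho_{n+1}$. In each cube $\Delta$ meeting $\Xi_k$, pick a point $\xi_\Delta\in\Xi_k$, and use its family on
$$\big((\cC_n\cap{\rm int}\,\Delta)\times(0,\varrho_{n+1}]\big)\cap\mathcal E_{\xi_\Delta}.$$
These disjoint sets have total measure at least $(|\cC_n|-C\delta)\varrho_{n+1}$, with $C$ independent of $\delta$. For small $\delta$, a union of large compact subsets of them is a suitable $\cC_{n+1}$, and \eqref{cauchy} holds.

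Let $n>N$ and $0<|k|<n$. By ${\rm D}_n$ and Proposition~\ref{step}-(ii), the continuous functions $k\cdot\nu$ and $k\cdot\omega$ do not vanish on $\cC_n$. Let $\gamma_n>0$ bound all their moduli from below. We impose $\sum_{i\geqslant n}\epsilon_i\leqslant\gamma_n/(4n)$.

\textbf{Step 2: the limit.} Let $\cC$ be the set of $\xi$ such that $(\xi_1,\ldots,\xi_n)\in\cC_n$ for all $n\geqslant N$. It is compact and has measure at least $1-\varepsilon$. Fix $\xi\in\cC$. By \eqref{cauchy}, the tori $\cT_n$ converge for ${\rm d}_{s_\infty}$ to a limit $(z,c,\mu,B,\Phi)$ on $\T^{\mathbb N^*}$, which is within $\varepsilon$ of $\cT_0$. By the choice of the $\epsilon_n$, each of the sequences $(\mu_j)$ and $(\omega_j)$ is rationally independent. This gives (ii). By Lemma~\ref{analytic}, the equation $\partial_tz=U(z)$ passes to the limit. So it is solved by $e^{\ii ct}z(\varphi+\mu t,\theta)$, and this gives (iii). The area passes to the limit as well. At each finite level it is conserved along a dense orbit, hence equal to $\pi$ for all $\varphi$.

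On $|{\rm Im}\,\theta|\leqslant s_\infty$ we have $z=e^{\ii\theta}Z$, where $Z$ and the extension of $\bar Z$ are $1+O(\varepsilon)$. The polar angle $\vartheta=\theta+\frac1{2\ii}\log(Z/\bar Z)$ can thus be inverted on $|{\rm Im}\,\vartheta|<S$. We set $\mathbf r=\frac{b^2}2(Z\bar Z-1)$, as a function of $(\varphi,\vartheta)$. It is $O(\varepsilon)$, and it is continuous in $\varphi$ for the product topology. After dividing $\varepsilon$ by a constant, this gives (i), except for injectivity.

Suppose that $\varphi$ and $\tilde\varphi$ give the same patch. By uniqueness for \eqref{Euler} and for its particle paths, there is $\tilde\theta$ such that $z(\varphi+\mu t,0)=z(\tilde\varphi+\mu t,\tilde\theta)$ for all $t$. As the $\mu_j$ are rationally independent, we may compare coefficients. The index $l=0$ gives $\tilde\theta=0$. The index $l=-\ee_j$ then gives $\varphi_j=\tilde\varphi_j$, because $\xi_j>0$. So the map is injective, and it is a homeomorphism onto its image by compactness.

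\textbf{Step 3: full dimension.} The map $f\mapsto f(\vartheta(\theta))\,\partial_\theta\vartheta$ is an isomorphism of $L^2_0(\T)$ which preserves $\mathcal W$. It sends $\partial_{\varphi_j}\mathbf r$ to $b^2a_j\rho_j$. It is therefore enough to study the closed span $\mathcal V$ of the functions $\rho_j(\varphi,\cdot)$.

At each finite level, $\cL\rho_j=0$ and the symmetry of $\mathbf G$ give $\nu\cdot\partial_\varphi\mathcal W(\rho_j,\rho_k)=0$. So $\mathcal W(\rho_j,\rho_k)$ is constant in $\varphi$. It is also odd, hence zero. In the limit, $\mathcal V$ is isotropic.

By \eqref{tangent}, there are numbers $\lambda_j'\in[\frac12,2]$ such that
$$\lambda'_j\rho_j=-\sin(\varphi_j+j\theta)+g_j,\qquad\|g_j\|_{L^\infty}\leqslant\varepsilon e^{-\sigma j}.$$
For small $\varepsilon$, the functions $\lambda'_j\rho_j$ and $\cos(\varphi_j+j\theta)$, $j\geqslant1$, thus form a Riesz basis of $L_0^2(\T)$. Let $f$ be $\mathcal W$-orthogonal to $\mathcal V$. After subtracting an element of $\mathcal V$, we may assume that $f=\sum f_j\cos(\varphi_j+j\theta)$. Then
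$$0=\mathcal W(\lambda_j'\rho_j,f)=\frac{f_j}{2j}+\mathcal W(g_j,f),\qquad\text{so that}\qquad|f_j|\leqslant2\varepsilon je^{-\sigma j}\|f\|_{L^2}.$$
Summing the squares gives $f=0$ for small $\varepsilon$. This proves (iv).

\textbf{Step 4: linear stability.} The linearization of \eqref{CD} is $\partial_t\rho+\partial_\vartheta(\mathsf V\rho+\int_\T G\rho'\,d\vartheta')=0$, where $\mathsf V$ is the angular velocity of the fluid on the boundary. Pull back the density $\rho\,d\vartheta$ by the particle paths. This change of unknown and its inverse are bounded on each $H^k$, uniformly in time, and the equation becomes $\partial_t\rho+\partial_\theta\mathbf G\rho=0$. At each finite level, $F=0$ and $B^2=0$. The propagator is then
$$\Phi(\varphi+\mu t)\,\diag(e^{\ii\mu_pt})\,\big({\rm Id}-tB(\varphi)\big)\,\Phi(\varphi)^{-1}.$$
The norm $\|\cdot\|_{s_\infty}$ controls the operator norm on every $H^k$. So this formula passes to the limit, and (v) follows. \qed

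\end{document}
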